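# Smooth periodic media with bound states: absolute continuity fails for Maxwell and Laplace operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth, periodic, lossless, anisotropic medium in $\mathbb R^3$ whose Maxwell operator has a nonzero eigenvalue. The same construction gives a smooth periodic metric on $\mathbb R^3$ whose Laplacian has an $L^2$ eigenfunction. This disproves the conjecture that self-adjoint second-order elliptic operators with smooth periodic coefficients have purely absolutely continuous spectrum.

## 1. Introduction

Consider the anisotropic Maxwell system
$$i\operatorname{curl}H=\omega\varepsilon E,\qquad -i\operatorname{curl}E=\omega\mu H. \tag{1}$$
Bögli, Ferraresso, Marletta and Tretter [2] studied its essential spectrum, also allowing conductivity, when the coefficients have constant limits at infinity. The basic media without such limits are the periodic ones. Their spectrum is a union of bands with no singular continuous part. The spectral type therefore comes down to one question: can a band be flat, that is, can $\omega\ne0$ be an eigenvalue? For scalar second-order operators with smooth coefficients, the long-standing conjecture is that there are no eigenvalues [12, Conjecture 6.13].

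The best previous results are as follows.

* **Maxwell.** Absolute continuity holds for sufficiently regular *scalar* $\varepsilon,\mu$ (Morame [13], Suslina [18]). It fails for some matrix coefficients that are Hölder continuous of every order below one (Demchenko [3]). The smooth anisotropic case is recorded as open in [5].
* **Scalar operators.** Absolute continuity holds for constant leading coefficients [19, 17], in dimension two [16], under a reflection symmetry (Friedlander [6]), and for conformal products with a Euclidean factor (Krupchyk–Uhlmann [10]). Divergence-form operators have no eigenvalues near the bottom of the spectrum (Armstrong–Kuusi–Smart [1]). They have none at all for generic coefficients (Fu–Huang [7], who list the general smooth case as open). Filonov [4] gave a counterexample with Hölder coefficients.

The examples in [3, 4] have compactly supported eigenfunctions. Unique continuation rules this out for smooth coefficients. We show that eigenfunctions exist nevertheless.

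**Theorem 1.** For every $\nu>0$ there are $\omega>0$ and a $C^\infty$, $\mathbb Z^3$-periodic, real symmetric, positive definite matrix function $\varepsilon=\mu$ on $\mathbb R^3$ such that (1) has a nonzero Schwartz solution with $|E|+|H|\le Ce^{-|x|^\nu}$.

**Theorem 2.** There is a $C^\infty$, $\mathbb Z^3$-periodic, real symmetric, positive definite matrix function $a$ such that $-\operatorname{div}(a\nabla)$ has an eigenvalue in $L^2(\mathbb R^3)$. There is also a $C^\infty$, $\mathbb Z^3$-periodic Riemannian metric on $\mathbb R^3$ whose Laplace–Beltrami operator has an $L^2$ eigenfunction.

By periodicity these eigenvalues have infinite multiplicity. We make no claim about real-analytic coefficients.

**Outline.** We seek a solution $e^\varphi w$ with $w$ bounded and $\varphi\asymp-|x|^{\nu+1}/h$ at infinity. In a helical medium, $\varphi$ can be chosen so that the conjugated operator has approximate null vectors (wave packets) at every point outside a thin tube. A beam fills the tube. The sum solves the equation up to a rapidly decaying error, which we remove by changing the coefficients.

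A periodic change acts in all cells at once. A random choice of packet frequencies makes its side effects solvable, apart from one obstruction for each pair $\pm m$ of periods. Self-adjointness removes these obstructions, and a Newton iteration converges.

The packets come from Hörmander's bracket condition [9]. Adjusting coefficients to absorb an error is the method of the Pliś–Miller counterexamples to unique continuation; see [4] and, for rapid decay in nonperiodic media, [11]. The iteration is of Nash–Moser type, with counterterms in the spirit of [15].

## 2. Two first-order systems

The dot product is bilinear, $\omega=1/h$, and $\mathbb B(x,\rho)$ denotes a ball. We consider
$$\mathcal L_B=\sum_kS_k\partial_k-\omega B(x),$$
where the $S_k$ are constant real antisymmetric matrices and $B$ is real, symmetric and positive definite. There are two cases, each with a metric $g=g_B$.

**(M)** Here $\sum S_k\partial_k=\operatorname{curl}$ and $g^{-1}=B/\det B$, so $B^{-1}\operatorname{curl}=*d$ on one-forms. With $\mathcal H=dd^*+d^*d-\omega^2$,
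$$\mathcal L_B(*d+\omega-h\,dd^*)z=B\mathcal Hz .$$

**(A)** Here $\sum S_k\partial_k(z,v)=(-\operatorname{div}v,\nabla z)$. Write $B=\begin{pmatrix}\rho&c^T\\c&a^{-1}\end{pmatrix}$, $\tilde\rho=\rho-c\cdot ac$ and $g^{-1}=a/\tilde\rho$. Put
$$\mathcal H=\tilde\rho^{-1}\big(-\operatorname{div}a\nabla+\omega\operatorname{div}(ac)\big)-\omega^2 .$$
Then $\mathcal L_B(z,v)=(F_0,F_1)$ is equivalent to
$$v=ha(\nabla z-\omega cz-F_1),\qquad \tilde\rho\,\mathcal Hz=\omega F_0-(\operatorname{div}+\omega c\,\cdot)\,aF_1 .$$

In both cases, solving for $\mathcal L_B$ reduces to solving for $\mathcal H$. For a real weight $\phi$, count $\omega$ and $d\phi$ as being of order one. Then $e^{-\phi}\mathcal He^\phi$ has the scalar principal symbol
$$p(x,\xi)=|\xi|_g^2-|d\phi|_g^2-\omega^2-2i\langle\xi,d\phi\rangle_g .$$
Its bracket is
$$\beta(x,\xi)=-\tfrac14\{\operatorname{Re}p,\operatorname{Im}p\}=\nabla_g^2\phi(\xi,\xi)+\nabla_g^2\phi(d\phi,d\phi).$$

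We use three elementary facts.

*Green's identity.*
$$U\cdot\mathcal L_BV-V\cdot\mathcal L_BU=\sum_k\partial_k(U\cdot S_kV). \tag{2}$$

*Polarizations.* If $g^{-1}(\zeta,\zeta)=-\omega^2$, the kernel of $\sum\zeta_kS_k-\omega B$ is a complex line. Call its nonzero elements $\alpha$ polarizations. Antisymmetry gives $\alpha\cdot B\alpha=0$, so $\operatorname{Re}\alpha$ and $\operatorname{Im}\alpha$ are $B$-orthogonal and of equal length.

*Symmetric interpolation.* Let the matrix $X$ have independent columns, and put $X^+=(X^*X)^{-1}X^*$. If $X^TY$ is symmetric, then
$$F=YX^++(YX^+)^T-(X^+)^TX^TYX^+ \tag{3}$$
is symmetric and $FX=Y$. For one column there is no condition.

## 3. The medium and the weight

We may assume $\nu\ge1000$. Write $x=(t,y)\in\mathbb R\times\mathbb R^2$, $r=\langle x\rangle=(1+|x|^2)^{1/2}$ and $r_m=\langle x\rangle+\langle x-m\rangle$.

**Proposition 3.** There are smooth real functions $\Phi,\Phi_1$, a number $R$, and, for each large $L\in10\pi\mathbb Z$, a smooth metric $g_0$, periodic under $\Gamma=L\mathbb Z^3$, with $g_0^{-1}=n^{-2}G$ and $\det G=1$. They have the following properties, in which all constants, including the bounds on $g_0$, are independent of $L$.

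(a) $|\partial^\alpha\Phi|\le C_\alpha r^\nu$ for $|\alpha|\ge1$. For $r\ge R-20$, $|\nabla\Phi|\ge cr^\nu$ and $\Phi\le-cr^{\nu+1}$.

(b) There is a solid torus $\{d\le5\delta\}\subset\{r<R-20\}$, with coordinates $(\tau,z)$ in a circle times a disc and $d=|z|$, outside which $\Phi_1=\Phi$. We have $\Phi_1\ge\Phi$ for $d\le2\delta$ and $\Phi_1\le\Phi$ elsewhere, strictly for $3\delta\le d\le4\delta$. For $d\le4\delta$, $\Phi_1$ is a function of $d^2$ with negative derivative, and $\zeta=d\Phi_1+iK\,d\tau$ satisfies $g_0^{-1}(\zeta,\zeta)=-1$ for a constant $K>0$.

(c) Take $g=g_0$, $\omega=1$ and $\phi=\Phi$. At every $x$ outside $\{d<\delta\}$ there is $\xi$ with $p=0$ and $\beta\ge cr^{3\nu}$.

(d) For each $m\in\Gamma\setminus0$, the function $\Sigma_m=\Phi+\Phi(\cdot-m)$ has a critical point $X_m$ and is concave on $\mathbb B(X_m,c)$. We have $X_{-m}=X_m-m$ and $\langle X_m\rangle\asymp\langle X_{-m}\rangle\ge c|m|$. Moreover,
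$$|\nabla\Phi(x)-\nabla\Phi(x-m)|\ge cr_m^{\nu-1},\qquad |\nabla\Sigma_m(x)|\ge cr_m^{\nu-1}\min(1,|x-X_m|), \tag{4}$$
$$\Sigma_m(x)-\Sigma_m(X_m)\le-cr_m^{\nu-1}\min(1,|x-X_m|)^2,\qquad |X_m-X_{m'}|\ge c/\langle X_m\rangle\quad(m'\ne m). \tag{5}$$

*Proof.* **Step 1: a helical medium.** Let $G=1\oplus A(t)$, where $A(t)$ is $\operatorname{diag}(2,\frac12)$ rotated through the angle $t/10$. On $p=0$ the bracket of $n^2p$ is
$$\hat\beta=n^4\beta=\nabla^2\Phi(\xi,\xi)+\nabla^2\Phi(d\Phi,d\Phi)+\tfrac12G(dn^2,d\Phi),$$
with Hessians taken in the metric $G^{-1}$. The condition $p=0$ reads $G(\xi,d\Phi)=0$ and $|\xi|_G^2=n^2+|d\Phi|_G^2$.

First put $n=0$ in these formulas and let $\Phi$ be linear, with $d\Phi=(\cos\alpha,e\sin\alpha)$ at the point considered. Here $e,e'$ are $A$-orthonormal. Put $q=A'(e,e)/2$ and $q'=A'(e,e')/2$. Since $\det A=1$, we have $A'(e',e')=-2q$. For $\xi=a_1(-\sin\alpha,e\cos\alpha)+a_2(0,e')$ with $a_1^2+a_2^2=1$, the bracket is
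$$\begin{aligned}\beta_0&=\xi_tA'(\xi_y,\Phi_y)-\tfrac12\Phi_t\big[A'(\xi_y,\xi_y)-A'(\Phi_y,\Phi_y)\big]\\
&=q\cos\alpha\,\big[-a_1^2+(1+\sin^2\alpha)a_2^2\big]-2q'a_1a_2 .\end{aligned}\tag{6}$$
Since $A'\ne0$, this form is indefinite unless $\cos\alpha=q'=0$. At $t=0$ the matrix $A^{-1}A'$ has eigenvectors $(1,\pm2)$ and eigenvalues $\pm3/20$. So $q'=0$ exactly when
$$\arg e-t/10\in Z:=\pm\arctan2+\pi\mathbb Z,$$
and then $|q|=3/40$.

**Step 2: large $r$.** Let $\vartheta=\arg y$ and $\tilde t=t-10y_2/r$. Choose smooth functions as follows.

* $\ell\ge0$ is even and convex, with $|\ell'|<1$ on $(-1,1)$ and $|\ell'|=1$ elsewhere.
* $\chi_1\in C_c^\infty((-1,1);[0,1])$ equals $1$ on the compact set $\{\ell''\ge\frac3{40}|\ell'|\}$.
* $\ell_1$ is $\pi$-periodic, small in $C^1$, and supported within $0.1$ of $Z$. On $Z$ it satisfies $\ell_1=\ell_1'=0$ and $\ell_1''<-100\max\ell''$.

For small $\kappa>0$ put
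$$F=\ell(\tilde t)+\chi_1(\tilde t)\ell_1(\vartheta-t/10),\qquad \Phi=-\frac{r^{\nu+1}}{\nu+1}-\kappa r^\nu F\quad(r\text{ large}).$$
Define $\Phi_0$ on all of $\mathbb R^3$ by the same formula without the $\ell_1$ term. Let $\mathcal K$ be the support of that term.

Call $|\partial_t\Phi|/|\nabla_y\Phi|$ the slope. Where $|\tilde t|\ge1$, put $\lambda=1+\kappa\nu|t|/r$. Up to $O(1/r)$ we have $r^{-\nu}|\partial_t\Phi|=\kappa+\lambda|t|/r$ and $r^{-\nu}|\nabla_y\Phi|\le\lambda$ there. For $\kappa^2\nu\le1$ and $\ell_1$ small in $C^1$, both $\Phi$ and $\Phi_0$ therefore satisfy
$$\text{slope}\ge\kappa-O(1/r)\ \text{ if }|\tilde t|\ge1,\qquad \text{slope}\le(1-c)\kappa+O(1/r)\ \text{ on }\mathcal K. \tag{7}$$

For $|t|\ge11$ the Euclidean Hessian of $\Phi$ is $O(r^{\nu-1})$. By (6) and (7), some characteristic $\xi$ has $\hat\beta\ge cr^{3\nu}$ when $r$ is large.

For $|t|\le11$, let $r\to\infty$, so that $F$ becomes a function of $(t,\vartheta)$ in a compact set. With $\kappa'=\kappa r^\nu/|d\Phi|_G\asymp\kappa$, we get in the limit $\cos\alpha=-\kappa'F_t$, $\arg e=\vartheta$ modulo $\pi$, and
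$$\hat\beta/|d\Phi|_G^3=\beta_0-\kappa'F_{tt}(a_1^2\sin^2\alpha+\cos^2\alpha).$$
At $(a_1,a_2)=(1,0)$ this equals $\kappa'(qF_t-F_{tt})$. At $(0,1)$ it equals $-2\kappa'qF_t+O(\kappa^3)$.

Where $\vartheta-t/10\in Z$, our choices give either $F_{tt}<0$, or $F_t\neq0$ and $F_{tt}<|qF_t|$. Hence $\max(qF_t-F_{tt},-qF_t)\ge c$ on a neighbourhood of that set that does not depend on $\kappa$. Outside this neighbourhood $|q'|\ge c$, and the term $-2q'a_1a_2$ gives positivity for small $\kappa$.

So there is $R_0$ such that, for $r\ge R_0$, some characteristic $\xi$ has $\hat\beta\ge cr^{3\nu}$. After increasing $R_0$, this persists when $n^2\le2$ and $G(dn^2,d\Phi)\ge0$. For any fixed $C^1$ bound on $n^2$ it persists for all sufficiently large $r$.

**Step 3: the core.** The critical set of $\Phi_*=-(|x|^2-1)^2-4t^2$ consists of the origin, with signature $(-,+,+)$, and the circle $\gamma=\{t=0,|y|=1\}$ of transversally nondegenerate maxima. Both $\Phi_*$ and $\Phi$ decrease radially for large $r$. Extend $\Phi$ to $r<R_0$ by gluing it to $\Phi_*+C$ with a monotone radial cutoff. For large $C$ no new critical points arise.

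Let $(\tau,z)$ be Fermi coordinates about $\gamma$ for the metric $G^{-1}$. The same gluing in the variable $d=|z|$ makes $\Phi=\text{const}-d^2$ near $\gamma$. There $G(d\tau,d\Phi)=0$, and $|d\tau|_G=1$ on $\gamma$.

Fix $c_*<\min_{r\le R_0}\Phi$. For small $\delta$ put $\mathcal E=e^{(\Phi-c_*)/\delta^2}$, $K^2=1+\mathcal E|_\gamma$, and
$$n^2=1+\chi_2(\Phi)\mathcal E+K^2\chi_3(d/\delta)(|d\tau|_G^2-1).$$
Here $\chi_2$ increases from $0$ to $1$ on $[c_*-1,c_*]$, and $\chi_3$ decreases from $1$ to $0$ on $[4,5]$. The last term is $O(\delta\mathcal E)$, with gradient $O(\mathcal E)$.

On $\{\Phi\le c_*\}$, Step 2 applies. On the compact set $\{\Phi\ge c_*\}$ we have $|\xi|^2\le C\mathcal E$, and there are three regions.

* Near the origin, choose $\xi\perp d\Phi$ in a plane on which the Hessian is positive. Then $\hat\beta\ge c|\xi|^2-C|d\Phi|^2>0$.
* Near $\gamma$, choose $\xi\parallel d\tau$. Then $\hat\beta\ge\mathcal E(2d^2/\delta^2-Cd)$, which is positive for $d\ge\delta$ when $\delta$ is small.
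* Outside these two fixed neighbourhoods, $\hat\beta\ge\mathcal E(c/\delta^2-C)>0$.

For $d\le4\delta$ define
$$\Phi_1=\text{const}-(K^2-1)^{1/2}\int_0^d(1-e^{-u^2/\delta^2})^{1/2}\,du,$$
with $\Phi_1=\Phi$ at $d=2\delta$. Then $K^2|d\tau|_G^2-|d\Phi_1|_G^2=n^2$, and $\Phi_1-\Phi$ decreases strictly in $d$. Extend $\Phi_1$ as required in (b).

Take $R$ large and periodize the compactly supported function $n^2-1$. For large $L$, the last sentence of Step 2 covers its other translates. This proves (a)–(c).

**Step 4: proof of (d).** Convexity of $\ell$ gives $\partial^2(r^\nu\ell(\tilde t))\ge-Cr^{\nu-1}$. Thus $\partial^2\Phi_0\le-\frac12r^{\nu-1}$ if $\kappa$ was chosen small. Let $X_m$ maximize $\Phi_0+\Phi_0(\cdot-m)$. Integration along segments proves (4) for $\Phi_0$. Equality of the gradient norms at $X_m$ and $X_m-m$ gives the stated sizes.

It remains to consider $x\in\mathcal K\cup\{r\le R_0\}$ and $x'=x-m$. We claim that, for both $\Phi$ and $\Phi_0$, the sum of the gradients at $x,x'$ has norm at least $cr_m^\nu$, and their difference has norm at least $cr_m^{\nu-1}$.

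This is clear unless $r\asymp r'\ge cL$. By (7) it also holds if $|\tilde t'|\ge1$. Otherwise $|t|,|t'|\le11$, so $t=t'$. At both points $\nabla_y\Phi=-r^{\nu-1}y+O(r^{\nu-1})$, which gives the bound on the difference for large $L$. On $\mathcal K$ we have $|y_2|/r\ge0.3$, since otherwise $\vartheta-t/10$ would be within $0.8$ of $\pi\mathbb Z$. If the gradients were nearly opposite, $y_2'/r'$ would be close to $-y_2/r$. That would give $|\tilde t-\tilde t'|\ge5$, a contradiction.

The claim proves (4). It also shows that $\Phi=\Phi_0$ on balls of fixed radius about $X_{\pm m}$, which gives the concavity.

As the only critical point of $\Sigma_m$, $X_m$ is its maximum. Following the gradient flow from $x$ for length $\frac12\min(1,|x-X_m|)$ gives the first part of (5). Finally, (4) gives
$$|\nabla\Sigma_{m'}(X_m)|=|\nabla\Phi(X_m-m')-\nabla\Phi(X_m-m)|\ge c\langle X_m\rangle^{\nu-1},$$
and (a) gives the second part. ∎

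Put $B_0=nG$ in case (M) and $B_0=\operatorname{diag}(n^2,G^{-1})$ in case (A), so that $g_{B_0}=g_0$. Let $h\to0$ through values for which $e^{iK\tau/h}$ is single-valued. Fix a cutoff $0\le\chi\le1$ that equals $1$ for $d\le3\delta$ and is supported in $\{d<4\delta\}$.

**Lemma 4 (the beam).** There are a smooth field $\alpha$ of polarizations for $\zeta/h$, a field $\alpha_h=\alpha+O(h)$, and a periodic real symmetric $B_h=B_0+O(h)$, with errors in $C^\infty$, such that
$$\mathcal L_{B_h}(e^{(\Phi_1+iK\tau)/h}\alpha_h)=0\quad\text{on }\operatorname{supp}\chi .$$

*Proof.* Complex line bundles on a solid torus are trivial, so $\alpha$ exists. Put $j_k(\alpha)=\operatorname{Re}\alpha\cdot S_k\operatorname{Im}\alpha$. From $2i\,j\cdot\zeta=\bar\alpha\cdot B_0\alpha>0$ we get $j\cdot d\Phi_1=0$ and $j\cdot d\tau\ne0$.

Regard $j$ as a two-form. After multiplying $\alpha$ by a positive function, we have $j=\pm dz_1\wedge dz_2+(f_1dz_1+f_2dz_2)\wedge d\tau$ with $z_1f_2=z_2f_1$. Hence $j=\pm dz_1\wedge dz_2+d\Phi_1\wedge\varpi$ for a smooth one-form $\varpi$. With $j_h=j+\frac h2d\varpi$, the form $e^{2\Phi_1/h}j_h$ is closed.

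In case (M), $j=\pm\operatorname{Re}\alpha\times\operatorname{Im}\alpha$. In case (A), $j=\pm\operatorname{Im}(\bar\alpha_0\alpha')$, where $\alpha=(\alpha_0,\alpha')$ and $\alpha_0\ne0$. In both cases $\alpha\mapsto j$ is a submersion, so there is $\alpha_h=\alpha+O(h)$ with $j(\alpha_h)=j_h$.

Write $h\mathcal L_{B_0}(e^{(\Phi_1+iK\tau)/h}\alpha_h)=e^{(\Phi_1+iK\tau)/h}f$. Then $f=O(h)$, and (2) gives $\operatorname{Im}(\bar\alpha_h\cdot f)=0$. Formula (3), applied to real and imaginary parts, gives a real symmetric $F=O(h)$ with $F\alpha_h=f$. Cut $F$ off outside $\operatorname{supp}\chi$, periodize it, and add it to $B_0$. ∎

## 4. Waves

Put $N(x)=r^\nu/h$, so that $N\ge1/h$ and $r\le N^{0.001}$. Unless stated otherwise, $p$ and $\beta$ now refer to $\omega=1/h$ and $\phi=\Phi/h$.

The remaining parameters are chosen in this order: a large constant $C_1$, the period $L$, a large integer $s\ge100$, and a small $h$. Constants never depend on $h$ or on the stage of the iteration. **Exponents denoted by $C$ do not depend on $s$.**

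Call $B=B_h+b$ *admissible* if $b$ is a real symmetric $\Gamma$-periodic trigonometric polynomial with $|\hat b(k)|\le(h^{-1}+|k|)^{-s}$. The *degree* of $B$ is the largest $|k|$ occurring in $b$.

A *wave* of scale $\Lambda$, centre $(x_0,\xi)$ and bandwidth $\sigma$ is a function $e^{i\xi\cdot x}a(x)$ with
$$|\partial_x^\alpha a|\le C_{\alpha,l}\Lambda^C\sigma^{|\alpha|}\langle Y\rangle^{-l}\quad\text{for all }\alpha,l,\qquad Y=\Lambda^{1/2}(x-x_0). \tag{8}$$
We require $N(x_0)+|\xi|\lesssim\Lambda$ and $\Lambda^{0.7}\lesssim\sigma\lesssim\Lambda^{0.85}$. The wave is *normalized* if (8) holds without the factor $\Lambda^C$. A function is *negligible* if all its Schwartz seminorms are $O(\Lambda^{-\infty})$.

**Lemma 5.** Let $B$ be admissible of degree at most $\Lambda^{0.7}$, let $\phi\in\{\Phi/h,\Phi_1/h\}$, and put $P^\phi=e^{-\phi}\mathcal L_Be^\phi$.

(i) Let $f$ be a wave whose centre satisfies
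$$\text{(E)}\quad|p|\ge c\Lambda^{1.05}\sigma\qquad\text{or}\qquad\text{(S)}\quad\beta\ge c\Lambda^3 .$$
Then $P^\phi v-f$ is negligible for a wave $v$ with the same scale, centre and bandwidth.

(ii) Let $\phi=\Phi/h$ and $\Lambda=N(x_0)$, and suppose that $p=0$ and (S) hold at $(x_0,\xi)$. Then $P^\phi v$ is negligible for a normalized wave $v$ with this centre and bandwidth $\Lambda^{0.7}$, supported in $\mathbb B(x_0,\Lambda^{-0.499})$. Its amplitude is $e^{-\Theta(Y)}\alpha+O(\Lambda^{-0.3})$. Here $\alpha$ is a polarization with $|\alpha|\asymp1$, and $\Theta$ lies in a compact set of quadratic forms with positive definite real part. In case (A), $h\Lambda$ times the first component of $v$ is a normalized wave with amplitude $e^{-\Theta}+O(\Lambda^{-0.3})$.

*Proof.* By Section 2 it suffices in (i) to treat $\mathcal H^\phi=e^{-\phi}\mathcal He^\phi$. Let $\mathcal H^\flat$ be this operator with $b$ truncated to degree $\Lambda^{1/2}$. For $|\eta-\xi|\le\sigma\Lambda^{0.01}$, Taylor's formula gives
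$$\Lambda^{-3/2}e^{-i\eta\cdot x}\mathcal H^\flat e^{i\eta\cdot x}=Z_\eta+\Lambda^{-1/2}R_\eta .$$
The $R_\eta$ are equicontinuous on $\mathcal S(\mathbb R^3_Y)$. The scalar operator $Z_\eta$ is the constant $\Lambda^{-3/2}p(x_0,\eta)$ plus a linear form in $Y,D_Y$ with bounded coefficients. It satisfies $[Z_\eta,Z_\eta^*]=8\beta(x_0,\eta)/\Lambda^3$.

Under (E) the constant has modulus at least $c\Lambda^{1/4}$, so division by it is an approximate inverse.

Under (S), a metaplectic transformation from a compact family turns $Z_\eta$ into $Z=\partial_1+Y_1+\text{const}$, times a factor of size one. Since $ZZ^*=Z^*Z+2$, the operators $Q=(ZZ^*)^{-1}$, $ZQ$ and $Z^*Q$ have $L^2$ norm at most one. The algebra they generate is closed under commutation with $Y_k$ and $D_{Y_k}$, with coefficients independent of the constant in $Z$. Hence the right inverses $Z^*Q$ are equicontinuous on $\mathcal S$.

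In either case a finite Neumann series gives equicontinuous operators $T_\eta$ with
$$(Z_\eta+\Lambda^{-1/2}R_\eta)T_\eta=I+O(\Lambda^{-20})\quad\text{on }\mathcal S .$$

Let $\mathcal A$ be the space of amplitudes with the normalized seminorms (8). A unit partition of unity in $D_Y$ gives $a=\sum_{k\in\mathbb Z^3}e^{ik\cdot Y}a_k$. Integration by parts shows that the Schwartz seminorms of $a_k$ decay rapidly in $|k|\Lambda^{1/2}/\sigma$. Put
$$Ta=\sum_{|k|\le\sigma\Lambda^{-0.49}}e^{ik\cdot Y}T_{\xi+\Lambda^{1/2}k}\,a_k .$$
There are fewer than $\Lambda^2$ terms. So, acting on $\mathcal A$, we have $T=O(\Lambda^2)$ and $\Lambda^{-3/2}\mathcal H^\flat T=I+O(\Lambda^{-1})$. Admissibility and the degree bound give $\mathcal H^\phi-\mathcal H^\flat=O(\Lambda^{-10})$ on $\mathcal A$. Thus $\Lambda^{-3/2}\mathcal H^\phi T=I+O(\Lambda^{-1})$. Borel summation of the Neumann series proves (i), with uniform constants.

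For (ii), $Z_\xi$ annihilates a Gaussian $e^{-\Theta}$. Correct it first in $\mathcal S$ and then by the construction just given. For a constant $z_0$ this gives a wave $z$ with amplitude $e^{-\Theta}z_0+O(\Lambda^{-1/2})$ and with $\mathcal H^\phi z$ negligible.

In case (A), form the corresponding four-vector and divide by $h\Lambda$. In case (M), apply the conjugate of $\omega\Lambda^{-2}(*d+\omega-h\,dd^*)$. In an orthonormal frame its symbol has symmetric part $\Lambda^{-2}(\omega^2+\zeta\zeta^T)$, where $\zeta=d\phi+i\xi$. This has norm $\asymp1$, so a suitable unit vector $z_0$ gives $|\alpha|\asymp1$. Finally, cutting off at radius $\Lambda^{-0.499}$ makes a negligible change. ∎

## 5. Choosing the frequencies

Choose a maximal set of *sites* $x$ outside $\{d<\delta\}$ whose balls $\mathbb B(x,N(x)^{-1/2}/4)$ are disjoint. A site is *far* if $r\ge R-10$. Give each far site 2000 labels and every other site one label. For each label $j$ add a conjugate label $\bar j$ at the same site. Write $x_j$ for the site of $j$, and $N_j=N(x_j)$.

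Let $x$ be a far site, $N=N(x)$ and $m\in\Gamma$. The *$m$-neighbours* of $x$ are the far labels $i$ with
$$N/C_1\le N_i\le C_1N,\qquad |x_i+m-x|\le C_1N^{-0.499}.$$
There are $O(N^{0.003})$ of them for each $m$, and $O(r^3)$ values of $m$ occur.

By Proposition 3(c), each site has a covector with $p=0$ and $\beta\ge3c_1N^3$ for the metric $g_0$, where $c_1>0$ is fixed. At a far site these conditions hold on an arc of length $cN$ of the circle $p=0$. Assign to the far labels subarcs of length $N^{0.996}$, with opposite arcs for conjugate labels. Require that distinct labels whose sites are within $C_1^2N^{-0.499}$ get arcs at distance at least $N^{0.996}$. A greedy choice works, because earlier choices exclude length only $O(N^{0.999})$.

Choose $\xi_j^0$ independently and uniformly in these arcs, subject to $\xi^0_{\bar j}=-\xi^0_j$. At the other sites use the given covector and its negative.

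Each label will be assigned an admissible coefficient $B^{(j)}=B^{(\bar j)}$. Using its metric at $x_j$, project $\xi_j^0$ orthogonally to $d\phi^\perp$ and rescale so that $p=0$. Call the result $\xi_j$.

Now let $B$ be admissible with $\|B-B^{(j)}\|_\infty\le N_j^{-1}$ for the labels considered, and compute $p,\beta$ with $B$. For small $h$,
$$\beta(x_j,\xi_j)\ge2c_1N_j^3,\qquad |\xi_i-\xi_l|\ge cN^{0.996}\ \text{ for distinct $m$-neighbours $i,l$ of a site.} \tag{9}$$

Put $\rho_m=(N(X_m)+N(X_{-m}))^{-1/5}$. We use two overlapping types of far site.

* **Type I:** $x$ lies in no ball $\mathbb B(X_m,\rho_m)$. Its $m'$-neighbours with $m'\ne0$ are *foreign*. Put $\epsilon=N^{-1/4}$.
* **Type II:** $x\in\mathbb B(X_m,5\rho_m)$, where $m$ is unique by (5). Its $m$-neighbours are *partners*, and its $m'$-neighbours with $m'\ne0,m$ are *foreign*. Put $\epsilon=N^{-1/10}$.

For a given type, call a label $j$ at $x$ *good for $\eta$* if
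$$|p(x_i,\eta'\pm\xi_j+\xi_i)|\ge\epsilon N^2 \tag{10}$$
for both signs, every foreign $i$, and every $\eta'$ that equals $\eta$ or the frequency of a partner. If $j$ is good, so is $\bar j$.

**Lemma 6.** For small $h$ the $\xi_j^0$ can be fixed so that, for all such $B$ and $B^{(j)}$, each far site of either type has a good label for each $\eta$ with $|\eta|\le CN$.

*Proof.* Fix $x$, its type and $\eta$. In (10) and in the definition of the frequencies, replace all metrics by one matrix $g$ near $g_0(x)$. For $g=g_B(x)$ this changes (10) by $O(N^{1.501})$.

Condition on the choices at all other sites, and put $z=\eta'+\xi_i$. As $\xi_j$ runs over its circle, $N^{-2}p(x_i,z\pm\xi_j)$ is a trigonometric polynomial of degree one. With $\theta=d\phi(x)$ and $\theta'=d\phi(x_i)$, it equals
$$N^{-2}\big[|z|^2+|\theta|^2-|\theta'|^2\pm2\langle z,\xi_j\rangle-2i\langle\theta',z\pm\xi_j\rangle\big].$$
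Suppose its coefficients are at most a small number $\epsilon'$. Then the components of $z$ and $\theta'$ orthogonal to $\theta$ are $O(\epsilon'N)$. The imaginary constant term then gives $z=O(\epsilon'N)$, and the real one gives $|\theta|-|\theta'|=O(\epsilon'N)$. So some coefficient is at least $c\Delta$, where $\Delta=N^{-1}\min_\pm|\theta\pm\theta'|$.

By (4), $\Delta\ge cN^{-1/5}/r$ in type I. In type II, $\Delta\ge c/r$: use the first part of (4) and $d\phi(x)=-d\phi(x-m)+O(N^{0.8})$.

The set of angles where the polynomial has modulus at most $2\epsilon$ therefore has measure at most $C(\epsilon/\Delta)^{1/2}\le CN^{-0.0245}$. Restriction to a subarc costs a factor $CN^{0.004}$, and there are $O(N^{0.009})$ pairs $(\eta',i)$. Each label thus fails the bound $2\epsilon N^2$ with probability at most $N^{-0.01}$. All 2000 labels fail with probability at most $N^{-20}$.

Take a net of mesh $1$ in $\eta$ and mesh $1/N$ in $g$. It has $O(N^9)$ points, and passing to the nearest one changes (10) by $O(N)$. The total failure probability is at most $C\sum_xN(x)^{-11}$, which tends to zero with $h$. ∎

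## 6. The linearized equation

### 6.1 Approximate solutions

Define
$$e^\varphi=e^{\Phi/h}+\chi e^{\Phi_1/h},\qquad \lambda_0=e^{\Phi/h-\varphi},\qquad\lambda_1=e^{\Phi_1/h-\varphi},\qquad P_B=e^{-\varphi}\mathcal L_Be^\varphi .$$
Then $\lambda_0+\chi\lambda_1=1$ and $|\partial^\alpha\lambda_i|\le C_\alpha h^{-|\alpha|}$. Also $P_B\lambda_0=\lambda_0P^{\Phi/h}$ and $P_B\lambda_1=\lambda_1P^{\Phi_1/h}$. Outside the solid torus, $\lambda_0=1$.

Let $w_*=\operatorname{Re}(\chi\lambda_1e^{iK\tau/h}\alpha_h)$. The *packet* $w_j$ is $\lambda_0$ times the wave of Lemma 5(ii) for $(x_j,\xi_j)$ and $B^{(j)}$, with $w_{\bar j}=\overline{w_j}$. Put $M_0=h^{-100}$, take $B^{(j)}=B_h$ for $N_j\le M_0$, and set
$$w^0=w_*+\sum_{N_j\le M_0}w_j .$$
Lemmas 4 and 5 and Proposition 3(b) give $P_{B_h}w^0=O(h^\infty)$.

At each point of $\{r\le R+5\}$, either $w_*$ or some $w_j+w_{\bar j}$ has modulus at least $c$. Multiply these real terms by independent uniform factors in $[1,2]$. At each such point, $|w^0|\le2h^{30}$ then has probability $O(h^{30})$. Fix the factors, and absorb them into the notation, so that
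$$\big|\{r\le R+5:\ |w^0|\le2h^{30}\}\big|\le Ch^{30}. \tag{11}$$

Choose a real $\chi_0\in C_c^\infty((-1,1)^3)$ with $\sum_{z\in\mathbb Z^3}\chi_0(x-z)^2=1$. An *atom* is a function $a_\iota=\chi_0(x-z)e^{ik\cdot x}\mathbf e$, where $z,k\in\mathbb Z^3$ and $\mathbf e$ is a basis vector. Its scale is $\Lambda_\iota=N(z)+|k|$. There are $O(T^4)$ atoms of scale at most $T$, and
$$f=\sum_\iota c_\iota(f)a_\iota,\qquad c_\iota(f)=(2\pi)^{-3}\int f\cdot\bar a_\iota .$$

A *state of level $M\ge M_0$* consists of an admissible $B$ of degree at most $M^{0.7}$ and a real field
$$w=w_*+\sum_{N_j\le M}w_j+u,\qquad u=\sum_{\Lambda_\iota\le M^{1.01}}u_\iota a_\iota ,$$
where each $B^{(j)}$ has degree at most $N_j^{0.7}$ and
$$|u_\iota|\le\Lambda_\iota^{-s},\qquad\|B-B^{(j)}\|_\infty\le N_j^{-s}. \tag{12}$$
The terms of $w^0$ are never changed. Such fields $w$ are uniformly bounded.

Fix a state, and put $P=P_B$ and $M'=M^{3/2}$. Form $w^+$ by adding to $w$ the packets with $M<N_j\le M'$, built with $B^{(j)}=B$. Then $Pw^+=Pw+O(M^{-\infty})$.

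### 6.2 Removable errors

Put $\psi_m=\varphi+\varphi(\cdot-m)-\varphi(X_m)-\varphi(X_{-m})$. Let $\Gamma_+$ contain one element of each pair $\pm m\neq0$. For $m\in\Gamma_+$ with $N=N(X_m)\le M^{1.1}$, let $\theta_m$ be a standard bump of integral one on $\mathbb B(X_m,N^{-1/2})$. Choose a label $i$ at a site nearest to $X_{-m}$, and define the real counterterm
$$e_m=\theta_me^{-\psi_m}\frac{\operatorname{Re}w_i(\cdot-m)}{|w_i(\cdot-m)|^2}.$$

Call $f$ *$T$-localized* if $|N(x)^l\partial^\alpha f|\le C_{l,\alpha}M^CT^{l+|\alpha|}$ for all $l,\alpha$. For periodic functions take only $l=0$. We consider decompositions
$$f=Pv-bw^++\sum_mc_me_m+\varrho \tag{13}$$
in which

* $v$ is $M'$-localized;
* $b$ is complex symmetric, periodic and $M^{1.02}$-localized;
* $\sum|c_m|\le M^C$;
* $\varrho$ is $M^{1.01}$-localized.

Call $f$ *removable at scale $\Lambda$* if it has such a decomposition with $\|\varrho\|_{L^1}\le\Lambda^{C-s/2}$. Negligible functions are removable. So are sums of $\Lambda^C$ removable functions with coefficients at most $\Lambda^C$.

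**Lemma 7.** Let $f$ be a wave of scale $\Lambda\lesssim M'$ satisfying (E) or (S). Then $\lambda_0f$ is removable. There is $C_2$, independent of $L$, such that if $\Lambda\asymp|\xi|\ge C_2N(x_0)$, then $f$, $\lambda_0f$ and $\lambda_1f$ are all removable.

*Proof.* Apply Lemma 5(i) with $B$ truncated to degree $\Lambda^{0.7}$. The truncation error vanishes if $\Lambda\ge M$. Otherwise it is $M$-localized and of size at most $\Lambda^{C-0.7s}$. In the last assertion (E) holds for both weights, and $f=\lambda_0f+\lambda_1\chi f$. ∎

At a type II site write $w_i'=w_i(\cdot-m)$ for partners $i$. The Hessian of $\psi_m$ at its maximum is nonpositive, so
$$\beta(X_m,\xi)+\beta(X_{-m},\xi)\le0\quad\text{for all }\xi .$$
With (9), this shows that every partner frequency satisfies
$$|p(x,\xi_i)|\le CN^{1.8},\qquad\beta(x,\xi_i)\le0. \tag{14}$$

**Lemma 8 (a periodic correction).** Let $x$ be a site with $r\ge R-5$ and $N=N(x)\lesssim M^{1.02}$. Suppose that $|p(x,\eta)|\le CN^{1.8}$, $\beta(x,\eta)\le c_1N^3$, and $j$ is good for $\eta$. Let $F$ be a symmetric matrix wave of scale $N$ and centre $(x,\eta-\xi_j)$, supported in $\mathbb B(x,CN^{-1/2})$. Its bandwidth is $N^{0.7}$; bandwidth $N^{0.85}$ is also allowed in type II if $-\eta$ is a partner frequency.

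Then, modulo a function removable at scale $N$, the periodization of $F$ satisfies
$$F^{\rm per}w^+\equiv Fw_j+(Fw_i')(\cdot+m).$$
The last term is present only in type II, and only if a partner $i$ has $|\eta+\xi_i|\le N^{0.85}$. By (9) there is at most one such $i$.

*Proof.* By (9) and the bound on $\beta(x,\eta)$, every $0$-neighbour $l$ satisfies
$$c_0N\le|\eta\pm\xi_l|\le CN,$$
with constants independent of $C_1$ and $L$. We examine the terms of $w^+$ that meet $\operatorname{supp}F^{\rm per}$.

*Low frequencies.* The product of $F^{\rm per}$ with a packet or atom of scale below $N/C_1$ is a wave of scale $N$ and frequency at least $c_0N/2$, possibly times $\lambda_0$. For large $C_1$ the last part of Lemma 7 applies. The beam and the packets that are not far can meet only a nontrivial translate of $F$. This forces $\langle x\rangle\ge L/2$, so the same argument covers them for large $L$.

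*Other atoms of $u$.* By (12) they contribute at most $N^{C-s}$ in $L^1$. They occur only if $N\le C_1M^{1.01}$, so their contribution is $M^{1.01}$-localized.

*Packets with $N_l>C_1N$.* The product is a wave of scale $N_l$ centred at $(x_l,\xi_l+\eta-\xi_j)$. It satisfies (S) for large $C_1$. The remainders $N_l^{C-s/2}$ sum to a bound of the required form.

*Foreign packets.* Condition (10) gives (E).

*$0$-neighbours and partners.* The vectors $\eta,\xi_j,\xi_l$ lie within $O(N^{0.8})$ of the circle $p(x,\cdot)=0$. For three points $a,b,c$ on a circle of radius $\rho$ about the origin,
$$\big||a+b+c|^2-\rho^2\big|=|a+b|\,|b+c|\,|c+a|/\rho .$$
This follows from the complex identity $(a+b+c)(ab+bc+ca)-abc=(a+b)(b+c)(c+a)$. Therefore
$$|p(x_l,\eta-\xi_j+\xi_l)|\ge c\,|\xi_l-\xi_j|\,|\eta+\xi_l|-CN^{1.8}.$$
For a $0$-neighbour $l\ne j$ this is at least $cN^{1.996}$. For a partner, (14) gives $|\xi_l-\xi_j|\ge cN$. So for partners other than the exceptional $i$ the bound is at least $cN^{1.85}$, and it is at least $cN^{1.996}$ when $-\eta$ is a partner frequency. In each case (E) holds. ∎

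Fix $m\in\Gamma_+$ with $N=N(X_m)\lesssim M^{1.02}$. A *resonant error* is a function
$$\sum_if_i+\sum_jf_j'(\cdot+m),$$
where $i$ ranges over labels near $X_{-m}$ and $j$ over labels near $X_m$. The $f_i$ and $f_j'$ are waves of scale $N$ and bandwidth $N^{0.85}$, centred at $(x_i+m,-\xi_i)$ and $(x_j,-\xi_j)$ respectively. Each is supported within $CN^{-1/2}$ of its centre and in $\mathbb B(X_m,2\rho_m)$.

**Lemma 9.** Resonant errors are removable at scale $N$.

*Proof.* Define the *charge*
$$q=\sum_if_i\cdot w_i'-\sum_jf_j'\cdot w_j .$$
It satisfies $|\partial^\alpha q|\le C_\alpha N^{C+0.85|\alpha|}$.

**Zero charge.** Suppose $q=0$. By a partition of unity we may assume that all terms are supported in one ball of radius $N^{-1/2}$. Choose a good label $j_0$ at a nearest site. Choose a good label $i_0$ at a site nearest to the translate of the ball by $-m$. Both sites have type II, and $|w_{j_0}|,|w'_{i_0}|\ge c$ on the ball.

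Suppose $j=j_0$ or $i=i_0$, and let $F$ be a symmetric matrix wave of frequency $-\xi_i-\xi_j$. By Lemma 8 and (14), we may subtract $Fw_j$ from $f_i$ and, at the same time, $Fw_i'$ from $f_j'$. Since $F$ is symmetric, the charge does not change.

Using (3), first cancel each $f_i$ with $j=j_0$. Then cancel each $f'_j$ with $i=i_0$. Only $f_{i_0}$ remains, and $f_{i_0}\cdot w'_{i_0}=0$.

The vectors $w_{j_0}$ and $\overline{w_{j_0}}$ are uniformly independent. After replacing $j_0$ by $\bar j_0$ if necessary, Lemma 5(ii) shows that $w_{j_0}$ and $w'_{i_0}$ are uniformly independent on the ball. Formula (3) now gives $F$ with $Fw_{j_0}=f_{i_0}$ and $Fw'_{i_0}=0$. This removes the last term.

**General charge.** Bogovskiĭ's operator [8, §III.3]
$$\mathcal Bf(x)=\int f(x-z)\,z\int_0^\infty\theta_m(x+tz)(1+t)^2\,dt\,dz$$
satisfies $\operatorname{div}\mathcal Bf=f-\theta_m\int f$ for $f\in C_c^\infty$. The field $\mathcal Bf$ is supported in the convex hull of $\operatorname{supp}f\cup\operatorname{supp}\theta_m$. Write $\psi=\psi_m$, and put $J=e^{-\psi}\mathcal B(e^\psi q)$ and $c_m=\int e^\psi q$. Then
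$$q=e^{-\psi}\operatorname{div}(e^\psi J)+c_m\theta_me^{-\psi}. \tag{15}$$

In the integral, $x$ lies between $x-z$ and a point of $\operatorname{supp}\theta_m$, where $\psi\ge-C$. Since $\psi$ is concave and nonpositive on $\mathbb B(X_m,2\rho_m)$, we get $\psi(x-z)\le\psi(x)+C$. Also $|\nabla\psi|\le CN^{0.8}$ on that ball. The kernel and its $x$-derivatives are bounded by $C_\alpha N^{(3+|\alpha|)/2}|z|^{-2}$. Differentiating under the integral gives $|\partial^\alpha J|\le C_\alpha N^{C+0.85|\alpha|}$.

Cut $J$ into pieces supported in balls of radius $N^{-1/2}$. For each piece $\tilde J$ take a nearest partner $i$. There are waves $d_i,d_{\bar i}$ of frequencies $-\xi_i,\xi_i$ such that
$$w_i'\cdot S_kd_i+w_{\bar i}'\cdot S_kd_{\bar i}=\tilde J_k .$$
In case (M), this holds because the cross products with two independent vectors together span $\mathbb C^3$. In case (A), take $d_{\bar i}=0$ and $d_i=(0,-\tilde J/(w_i')_0)$, using the last part of Lemma 5(ii).

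The sum of all the terms $P_{B^{(i)}}d_i$ is a resonant error. Since $P_{B^{(i)}}w_i$ is negligible, (2) shows that its charge is $e^{-\psi}\operatorname{div}(e^\psi J)$ plus a negligible function. This sum is removable: $\omega(B-B^{(i)})d_i$ vanishes if $N_i>M$, and otherwise it is $M$-localized and of size at most $N^{C-s}$.

The counterterm $e_m$ is a resonant error of charge $\theta_me^{-\psi}$. By (15), subtracting $c_me_m$ and the above sum leaves a negligible charge. A negligible change of the $f_i$, by multiples of $\overline{w_i'}/|w_i'|^2$, makes the charge zero. ∎

**Proposition 10.** For $s$ large and $h$ small, every atom with $\Lambda_\iota\le M^{1.02}$ has a decomposition (13) with $\|\varrho_\iota\|_{L^1}\le C\Lambda_\iota^{-10}$.

*Proof.* Let the atom have position $z$ and frequency $\eta$.

**Case 1: $\langle z\rangle\ge R$ or $\Lambda_\iota\ge h^{-2}$.** We show that the atom is removable at scale $\Lambda_\iota$. Cut it into waves supported in balls of radius $\Lambda_\iota^{-1/2}$. If $|\eta|/N(z)$ is large, Lemma 7 applies.

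Otherwise $\langle z\rangle\ge R$, and each piece $f$ is a wave of scale $N=N(x)$ and bandwidth $N^{0.7}$ at a site $x$ with $r\ge R-5$. If $|p(x,\eta)|\ge N^{1.75}$ or $\beta(x,\eta)\ge c_1N^3$, use Lemma 7. If not, choose a good label $j$, using type I whenever it applies, and solve $Fw_j=f$ by (3). Lemma 8 leaves at most one term. It is a wave of frequency $-\xi_j$ and bandwidth $N^{0.85}$ in the partner cell. This is a resonant error, and Lemma 9 applies.

**Case 2: $\langle z\rangle<R$ and $\Lambda_\iota<h^{-2}$.** On the support of the atom, $w^+=w^0+u$. Let $\chi_4$ be a smooth function of $|w^0|^2/h^{60}$ that equals $1$ for $|w^0|\le h^{30}$ and $0$ for $|w^0|\ge2h^{30}$. By (11), $\|\chi_4a_\iota\|_{L^1}\le Ch^{30}$. This term is $M$-localized, and we put it into $\varrho_\iota$.

Solve $Fw^0=(1-\chi_4)a_\iota$ by (3). Then $|\partial^\alpha F|\le C_\alpha h^{-30-31|\alpha|}$. The other terms of $F^{\rm per}w^+$ are of three kinds.

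* The term $F^{\rm per}u$ is $M^{1.01}$-localized, with $L^1$ norm at most $h^{s-C}$.
* For $N_l>h^{-50}$, $F^{\rm per}w_l$ is a wave centred at $(x_l,\xi_l)$ and satisfies (S).
* The remaining products are supported in $\{r\ge L/2\}$. Up to $O(h^\infty)$ in $\mathcal S$, they are combinations of Case 1 atoms of scale at most $h^{-51}$, with coefficients at most $h^{-C}$.

The total remainder is at most $Ch^{30}+h^{s/2-C}\le C\Lambda_\iota^{-10}$. ∎

## 7. The iteration

Fix $s$ as in Proposition 10. Let $f=Pw^+$, and suppose that $\epsilon:=\|f\|_\infty\le M^{-K_0}$, where $K_0$ is a large constant depending on $s$. The function $f$ is $M^{1.01}$-localized.

**Linear step.** Let $\mathcal I=\{\iota:\Lambda_\iota\le M^{1.02}\}$. An $M^{1.01}$-localized function differs from its expansion over $\mathcal I$ by $O(M^{-\infty})$. The matrix $\mathcal R=(c_{\iota'}(\varrho_\iota))$ has norm at most $C\sum\Lambda_\iota^{-10}\le\frac12$ on $\ell^\infty(\mathcal I)$.

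Combine the decompositions of Proposition 10 with the coefficients $(I-\mathcal R)^{-1}(c_\iota(f))$, and take real parts. This gives real $v,b,c_m$ with
$$f=Pv-bw^++\sum c_me_m+O(M^{-\infty}).$$
They satisfy the bounds listed after (13), multiplied by $\epsilon$. Truncate $v$ to atoms of scale at most $(M')^{1.01}$, and $b$ to degree $(M')^{0.7}=M^{1.05}$. Both changes are $O(M^{-\infty})$. Put
$$\tilde B=B-hb,\qquad\tilde w=w^+-v .$$
Since $P_{\tilde B}=P+b$,
$$P_{\tilde B}\tilde w=\sum c_me_m+f_2,\qquad\|f_2\|_\infty\le M^C\epsilon^2+O(M^{-\infty}). \tag{16}$$

For large $K_0$, the changes in $B$, in its Fourier coefficients and in the $u_\iota$ are at most $M^C\epsilon\le M^{-2s-1}$. All scales involved are at most $M^2$. We start from $(B_h,w^0)$ and use the levels $M_{k+1}=M_k^{3/2}$, for which $\sum M_k^{-1}<1$. So the accumulated changes respect admissibility and (12). Thus $(\tilde B,\tilde w)$ is a state of level $M'$.

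**The counterterms are quadratically small.** The operator $\mathcal L_{\tilde B}$ is symmetric and commutes with translations by $\Gamma$. For the compactly supported real field $W=e^\varphi\tilde w$ this gives
$$\int\mathcal L_{\tilde B}W\cdot\big(W(\cdot-m)-W(\cdot+m)\big)=0 .$$
Equivalently,
$$\int P_{\tilde B}\tilde w\cdot V_m=0,\qquad V_m=e^{\psi_m}\tilde w(\cdot-m)-e^{\psi_{-m}}\tilde w(\cdot+m). \tag{17}$$

By (5),
$$\psi_m(x)\le-ch^{-1}r_m^{\nu-1}\min(1,|x-X_m|)^2 .$$
The difference $\varphi-\Phi/h$ is $O(1/h)$ and supported in the solid torus, so it does not affect this bound for large $L$. In particular $\|V_m\|_{L^1}\le M^C$.

For $m'\ne m$, (5) gives $e^{\psi_{m'}}\le e^{-c|m|/h}$ on $\operatorname{supp}e_m$. Moreover,
$$\int e_m\cdot e^{\psi_m}\tilde w(\cdot-m)=1+O(h).$$
Indeed, the two conjugate packets used to define $e_m$ contribute $\frac12$ each. All other packet products oscillate by (9) and have negligible integrals, and the atoms contribute $O(N(X_m)^{4-s})$.

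So the matrix $\big(\int e_m\cdot V_{m'}\big)$, indexed by the counterterms, is $I+O(h)$ on $\ell^\infty$. Equations (16) and (17) give $|c_m|\le M^C\|f_2\|_\infty$. If $\epsilon_k$ denotes $\epsilon$ at level $M_k$, we conclude that
$$\epsilon_{k+1}\le M_k^C\epsilon_k^2+O(M_k^{-\infty}), \tag{18}$$
with constants independent of $k$ and $h$.

**Convergence.** Take $K_0\ge2C+5$. Since $\epsilon_0=O(h^\infty)$, for small $h$ inequality (18) gives $\epsilon_k\le M_k^{-K_0}$ for all $k$. Fix such an $h$.

If $\epsilon_k\le M_k^{-K'}$ for all large $k$, with $K'\ge K_0$, then (18) gives the same statement for $K'+1$. Hence $\epsilon_k=O(M_k^{-\infty})$. By their localization bounds, the corrections $b$ are summable in $C^\infty$ and the corrections $v$ in $\mathcal S$. The sum of all packets is locally finite and bounded, and its derivatives grow at most polynomially.

In the limit we obtain a smooth, periodic, real symmetric, positive definite $B$ and a smooth bounded real $w$ with $P_Bw=0$. On $\gamma$ we have $w=w_*+O(h)\ne0$. Therefore
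$$W=e^\varphi w\in\mathcal S\setminus\{0\},\qquad\mathcal L_BW=0,\qquad|W|\le Ce^{-c|x|^{\nu+1}} .$$

**Proof of Theorem 1.** In case (M), $\operatorname{curl}W=\omega BW$. Take $\varepsilon=\mu=B$, $E=W$ and $H=-iW$. These solve (1), and the divergence constraints follow because $\omega\ne0$. Rescale $\Gamma$ to $\mathbb Z^3$. ∎

**Proof of Theorem 2.** In case (A), the first component $z$ of $W$ determines $W$ and so is nonzero. By Section 2,
$$-\operatorname{div}(a\nabla z)=Vz,\qquad V=\omega^2\tilde\rho-\omega\operatorname{div}(ac).$$
Here $V>0$, because $B=B_0+O(h)$ in $C^1$.

By Moser's theorem [14], a diffeomorphism of $\mathbb R^3/\Gamma$ isotopic to the identity carries $V\,dx$ to a constant multiple $\lambda\,dx$. Its lift turns the equation into $-\operatorname{div}(\tilde a\nabla\tilde z)=\lambda\tilde z$, with $\tilde a$ smooth, periodic and positive definite and $0\neq\tilde z\in L^2$.

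For the second assertion, consider
$$-\operatorname{div}(a\nabla f)-Vf+(\det a)f^5=0\quad\text{on }\mathbb R^3/\Gamma .$$
Small positive constants are subsolutions and large constants are supersolutions, so there is a smooth positive solution $f$. Define $g$ by $\sqrt{\det g}\,g^{-1}=f^2a$. Then $\sqrt{\det g}=f^6\det a$, and
$$-\operatorname{div}\big(f^2a\nabla(z/f)\big)=(f^6\det a)\,z/f .$$
Thus $-\Delta_g(z/f)=z/f$. Rescaling the period completes the proof. ∎
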